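\documentclass[reqno]{amsart}
\usepackage{mathtools,amssymb,enumitem}
\usepackage[letterpaper,margin=1.2in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\en}{\mathfrak{e}}
\newcommand{\norm}[2]{\Vert #1\Vert_{#2}}
\newcommand{\jap}[1]{\langle #1\rangle}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title[Large solutions of the Vlasov--Maxwell system]{Dispersion and modified scattering of large solutions to the relativistic Vlasov--Maxwell system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study global classical solutions of the relativistic Vlasov--Maxwell system in $\R^3$, for any number of species and for localized data of arbitrary size, without symmetry. We prove that the field energy in every timelike cone decays at the sharp rate $1/t$, that almost every particle has a subluminal asymptotic velocity, and that the field scatters to a free wave in $H^{-s}$ for all $s>0$. The particles that form the absolutely continuous part of the asymptotic velocity distribution undergo modified scattering, with an explicit logarithmic correction. A singular continuous part is not excluded.
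\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the large time behavior of a collisionless plasma. We consider finitely many species, indexed by $a$, with masses $m_a>0$ and charges $e_a\in\R$. Their densities $f_a(t,x,v)\ge0$ on $\R^3_x\times\R^3_v$ solve the relativistic Vlasov--Maxwell system
\begin{equation}\label{eq:VM}
\left\{
\begin{aligned}
&\partial_tf_a+\hat v_a\cdot\nabla_xf_a+e_a(E+\hat v_a\times B)\cdot\nabla_vf_a=0,\\
&\partial_tE=\curl B-j,\quad \partial_tB=-\curl E,\quad \Div E=\rho,\quad \Div B=0.
\end{aligned}
\right.
\end{equation}
Here $v_a^0=(m_a^2+|v|^2)^{1/2}$ and $\hat v_a=v/v_a^0$. The charge, current and number densities are
\[
\rho=\sum_ae_a\int f_a\,dv,\qquad j=\sum_ae_a\int\hat v_af_a\,dv,\qquad n=\sum_a\int f_a\,dv.
\]

Glassey--Strauss \cite{GS86} showed that classical solutions persist while the momenta stay bounded, and DiPerna--Lions \cite{DL89} constructed global weak solutions. For one species, a recent preprint of OpenAI \cite{OAI} proves global regularity for smooth data of any size with compactly supported density and finite energy. This leaves the question of how large solutions behave as $t\to\infty$.

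The available answers are perturbative or use symmetry. Decay was proved for small data by Glassey--Strauss \cite{GS87}, for nearly neutral data by Glassey--Schaeffer \cite{GSc88}, for spherically symmetric data by Horst \cite{H90}, and for perturbations of decaying solutions by Rein \cite{R90}. Modified scattering for small densities is due to Bigorgne \cite{B25}, who allows a large field, and to Pankavich--Ben-Artzi \cite{PB}. See also Breton \cite{Br26} and Mattingly--Pankavich--Ben-Artzi \cite{MPB}. We know of no earlier decay rate for general large solutions of \eqref{eq:VM}. Opposite charges attract, and so do parallel currents, so it is not clear beforehand that all of the plasma disperses.

More is known for the Vlasov--Poisson system. Illner--Rein \cite{IR96} and Perthame \cite{P96} proved that the field energy of a large plasma is $O(1/t)$. For small data, Ionescu--Pausader--Wang--Widmayer \cite{IPWW22} identified the logarithmic correction to the trajectories. Flynn--Ouyang--Pausader--Widmayer \cite{FOPW23} recovered it through the pseudo-conformal inversion, and Huang--Kwon \cite{HK24} developed that method for Riesz interactions. The method has three steps. One passes to the variables $(1/t,x/t,x-tv)$, shows that the field has a limit at $1/t=0$, and removes the nonintegrable part of the force by a volume preserving change of variables.

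Our aim is to carry out these three steps for large solutions of \eqref{eq:VM}. Put $F=E+iB$, and let $\PP$ be the orthogonal projection of $L^2$ onto divergence free fields. We call a solution on $[t_0,\infty)$ \emph{admissible} if it is $C^1$, if $F\in C([t_0,\infty);L^2)$, if the $f_a$ have compact support on each bounded time interval, and if
\begin{equation}\label{eq:data}
\jap{x}\,\PP F(t_0)\in L^2(\R^3).
\end{equation}
Condition \eqref{eq:data} concerns only the transverse part of the initial field, so any total charge is allowed. After a translation in time, we assume that $|x|\le t_0-1$ on the support of each $f_a(t_0)$.

A \emph{particle} is a point of the disjoint union $\Omega$ of these supports. We equip $\Omega$ with the finite measure $N$ given by $f_a(t_0)\,dx\,dv$. A particle has mass $m$, charge $e$, position $X(t)$, momentum $v(t)$ and velocity $\hat v(t)=\dot X(t)$. We write $U(t)=e^{-it\curl}$ for the free Maxwell group. The field at time $1$ of a unit charge moving along $x=ty$ is
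\begin{equation}\label{eq:K}
\mathcal K(q,y)=\frac{1-|y|^2}{4\pi}\,\frac{q-y+i\,y\times q}{(|q-y|^2-|y\times q|^2)^{3/2}},\qquad |y|<1.
\end{equation}

Our first result says that every admissible solution disperses.

\begin{theorem}\label{thm:A}
Consider an admissible solution of \eqref{eq:VM}, and let $0<\kappa<1$.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item (Decay) For all $t\ge t_0$,
\begin{gather}
\int_{|x|\le t}(t-|x|)|F|^2dx+t\sum_a\iint v_a^0\Big|\hat v_a-\frac xt\Big|^2f_a\,dx\,dv\le C,\label{eq:decay}\\
\int_{|x|\le\kappa t}\Big(|F|^2+\min\{n^{5/3},n^{4/3}\}\Big)dx\le\frac{C_\kappa}t.\label{eq:decay2}
\end{gather}
\item (Asymptotic velocities) For almost every particle, $q_\infty=\lim_{t\to\infty}X(t)/t$ exists and $|q_\infty|<1$. Moreover $(1-|q_\infty|^2)^{-1/2}\in L^1(N)$ and
\begin{equation}\label{eq:rate}
\norm{X(t)/t-q_\infty}{L^2(N)}+\norm{\hat v(t)-q_\infty}{L^2(N)}\le Ct^{-1/2}.
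\end{equation}
The distribution $\mu_a$ of $q_\infty$ over the species $a$ has no atoms.
\item (Interior field) Weakly in $L^2(|q|<\kappa)$,
\[
t^2F(t,tq)\rightharpoonup F_\infty(q)=E_\infty(q)+iB_\infty(q):=\sum_ae_a\int\mathcal K(q,y)\,d\mu_a(y).
\]
If $\sum_ae_a\mu_a\neq0$, in particular if the total charge is nonzero, then for $\kappa$ close to $1$ we have $\liminf_{t\to\infty}t\int_{|x|\le\kappa t}|F|^2dx>0$.
\item (Radiation) There is a divergence free $F_+\in L^2$ such that
\[
\norm{F(t)-U(t)F_+}{H^{-s}}\to0\quad\text{for every }s>0.
\]
If the momentum support stays bounded, this also holds for $s=0$.
\end{enumerate}
\end{theorem}

The second result describes the trajectories up to a vanishing error. Let $\mu=\sum_a\mu_a$, and call $y$ \emph{regular} if $\sup_{r>0}r^{-3}\mu(B(y,r))<\infty$. By the standard covering lemmas, Lebesgue almost every $y$ is regular, and the restriction of $\mu_a$ to the regular points is its absolutely continuous part $\mu_a^{\rm ac}$. For regular $y$ with $|y|<1$, the integral defining $F_\infty(y)$ converges absolutely, and we set
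\begin{equation}\label{eq:Z}
Z_a(y)=\frac{e_a}{m_a}\sqrt{1-|y|^2}\,(I-y\otimes y)\big(E_\infty(y)+y\times B_\infty(y)\big).
\end{equation}

\begin{theorem}\label{thm:B}
Consider an admissible solution of \eqref{eq:VM} and a species $a$.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item For almost every particle of this species with $q_\infty$ regular, there is $x_\infty\in\R^3$ such that
\begin{equation}\label{eq:traj}
X(t)=tq_\infty-Z_a(q_\infty)\log t+x_\infty+O(t^{-1/50}).
\end{equation}
\item There is $f_{a,\infty}\in L^1\cap L^\infty$ such that, as $t\to\infty$,
\begin{equation}\label{eq:modscat}
f_a\big(t,x+t\hat v_a-Z_a(\hat v_a)\log t,v\big)\rightharpoonup f_{a,\infty}(x,v)\quad\text{weakly-}*\text{ in }L^\infty.
\end{equation}
The distribution of $\hat v_a$ under $f_{a,\infty}\,dx\,dv$ is exactly $\mu_a^{\rm ac}$. Thus no mass is lost in \eqref{eq:modscat} if and only if $\mu_a$ is absolutely continuous, and in that case the convergence is weak in $L^1$.
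\end{enumerate}
\end{theorem}

\begin{remark}\leavevmode
\begin{enumerate}
\item Neither theorem assumes any bound on the solution as $t\to\infty$. For one species, they apply to all the global solutions of \cite{OAI} whose data satisfy \eqref{eq:data}. The proofs do not use \cite{OAI}.
\item The description is not complete. We do not rule out a singular continuous part of $\mu_a$, or even show in general that $\mu_a^{\rm ac}\ne0$. We also do not obtain the pointwise decay known for small data, strong convergence in \eqref{eq:modscat}, or the case $s=0$ of Theorem \ref{thm:A} (iv) without a bound on the momenta.
\item Since $t^3n(t,t\,\cdot)\rightharpoonup\mu$, there is no singular part if these functions are uniformly integrable along one sequence of times. If all $e_a$ are positive, then $\sum_a e_a\mu_a=\Div E_\infty$ is locally in $H^{-1}$, so $\mu$ gives no mass to sets of Hausdorff dimension less than $1$.
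\end{enumerate}
\end{remark}

We now describe the proofs. The inversion used in \cite{FOPW23,HK24} is not a symmetry of \eqref{eq:VM}, but it has a relativistic version that preserves phase space volume. Its Lyapunov functional survives as well. We obtain it by subtracting $\int m\sqrt{t^2-|X|^2}\,dN$ from the quantity in the classical dilation identity, for which see \cite{GS84}. The difference is nonnegative, and it decreases up to an integrable flux. In the nonrelativistic limit it is the functional of \cite{IR96,P96}. This gives the decay and the asymptotic velocities, and then the limit of the rescaled field. The radiation is constructed by pairing energy fluxes through light cones, in the spirit of Kato smoothing \cite{K66} and of Alinhac's ghost weight \cite{A01}.

For Theorem \ref{thm:B}, the difficulty is that the rescaled field is only bounded in $L^2_{\rm loc}$. Since particles are slower than light, the high frequency radiation is a total derivative along trajectories, up to small errors. A related use of timelike derivatives underlies \cite{GS86}. We absorb this derivative into the momentum variable. What is left is a force of Coulomb type, which we estimate on average over particles by Liouville's theorem. That estimate is borderline at the size $t^{1/2}$ which the Lyapunov functional allows for the rescaled momentum. The dissipation improves this size to $o(t^{1/2})$ along a sequence of times, and this is enough to start a stopping time argument.

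Section \ref{sec:2} introduces the transformation and collects facts about Maxwell's equations. Theorem \ref{thm:A} is proved in Section \ref{sec:3}, and Theorem \ref{thm:B} in Section \ref{sec:4}.

We write $B_r$ for the ball of radius $r$ about the origin, $\omega=x/|x|$, and $\jap x=(1+|x|^2)^{1/2}$. The notation $A\lesssim B$ means $A\le CB$, where $C$ may depend on the solution and on fixed parameters such as $\kappa$, but not on time or on the particle. We drop the index $a$ when we follow one particle. ``In measure'' refers to $N$.

\section{Preliminaries}\label{sec:2}

\subsection{Pseudo-conformal transformation}
Since $|\dot X|<1$, the quantity $t-|X(t)|$ is nondecreasing, and so it is at least $1$. Let $V_a(y)=m_ay/\sqrt{1-|y|^2}$ be the inverse of $v\mapsto\hat v_a$. For $|x|<t$ define
\begin{equation}\label{eq:inversion}
q=\frac xt,\qquad p=t\big(v-V_a(q)\big).
\end{equation}
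If $V_a$ is replaced by the identity, then $(1/t,q,-p)$ is the pseudo-conformal inversion. We keep $t$ as the time variable. The rescaled field and the Lorentz force are
\[
G(t,q)=t^2F(t,tq),\qquad \Lambda_y(E+iB)=E+y\times B.
\]

The map $v\mapsto\hat v$ has bounded first and second derivatives. Along a particle, Taylor's formula therefore gives
\begin{equation}\label{eq:qdot}
t\dot q=\hat v-q,\qquad|\hat v-q|\lesssim\frac{|p|}t,\qquad t^2\dot q=DV(q)^{-1}p+O\Big(\frac{|p|^2}t\Big),
\end{equation}
where $DV(q)^{-1}=m^{-1}\sqrt{1-|q|^2}\,(I-q\otimes q)$. Since $\dot v=e\Lambda_{\hat v}F$, it follows that
\begin{equation}\label{eq:pdot}
t\dot p=e\Lambda_{\hat v}G(t,q)+O_\kappa\Big(\frac{|p|^2}t\Big)\qquad\text{when }|q|\le\kappa<1.
\end{equation}

The characteristic flow preserves Lebesgue measure, so each $f_a$ stays bounded. We use this in the following form.

\begin{lemma}\label{lem:Liouville}
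Fix $t\ge t_0$, $\Pi>0$ and measurable maps $b_a:B_1\to\R^3$. Suppose that $|p(t)-b_a(q(t))|\le\Pi$ on a set $\Sigma\subset\Omega$. Then the distribution of $q(t)$ over $\Sigma$ has a density $\varrho_\Sigma$, and
\[
\norm{\varrho_\Sigma}{L^r}\lesssim\Pi^{3-3/r},\qquad1\le r\le\infty.
\]
\end{lemma}
\begin{proof}
The map $(x,v)\mapsto(q,p-b_a(q))$ preserves Lebesgue measure. This gives the case $r=\infty$. The case $r=1$ holds because $N$ is finite, and the others follow by interpolation.
\end{proof}

\subsection{Maxwell's equations}
In terms of $F$, the field equations are
\begin{equation}\label{eq:Maxwell}
\partial_tF=-i\curl F-j,\qquad(1-\PP)F=\nabla\Delta^{-1}\rho.
\end{equation}
The group $U(t)$ is unitary on every $H^s$. On divergence free fields it agrees with $\cos(t|D|)-i\curl|D|^{-1}\sin(t|D|)$, which is bounded on $L^2$ and has kernel supported in $\{|x|=|t|\}$. Hence \eqref{eq:data} implies
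\begin{equation}\label{eq:Huygens}
\norm{U(t-t_0)\PP F(t_0)}{L^2(|x|\le\kappa t)}\lesssim t^{-1}.
\end{equation}

Let $\en=\frac12|F|^2$, $S=E\times B$ and $\mathbb T=\en I-E\otimes E-B\otimes B$. Then $\operatorname{tr}\mathbb T=\en$ and
\begin{equation}\label{eq:conservation}
\partial_t\en+\Div S=-j\cdot E,\qquad\partial_tS+\Div\mathbb T=-(\rho E+j\times B).
\end{equation}
In particular, the energy $\mathcal E=\int\en\,dx+\int v^0dN$ is conserved. The Hermitian matrix $\Theta=I-i\,\omega\times$ satisfies
\begin{equation}\label{eq:Theta}
\Theta F\cdot\overline F=2(\en-\omega\cdot S)=|\omega\cdot F|^2+|\alpha|^2,\qquad\alpha:=E-(\omega\cdot E)\omega+\omega\times B.
\end{equation}

\begin{lemma}\label{lem:flux}
Let $\chi:\R\to[0,1]$ be smooth and nonincreasing, with $\chi(u)=0$ for $u\ge u_0$. Let $T>\max\{u_0,t_0\}$. Then
\[
\int_T^\infty\!\!\int|\chi'(t-|x|)|\,\Theta F\cdot\overline F\,dx\,dt\le2\mathcal E.
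\]
The same holds for $U(t)\psi$ in place of $F$, for any $\psi\in L^2$, with right side $\norm\psi{L^2}^2$.
\end{lemma}
\begin{proof}
Evaluate $\chi$ at $t-|x|$. By \eqref{eq:conservation} and $\dot v^0=e\hat v\cdot E$,
\[
\frac d{dt}\Big(\int\chi\en\,dx+\int\chi v^0dN\Big)=\int\chi'(\en-\omega\cdot S)\,dx+\int\chi'(1-\omega\cdot\hat v)v^0dN.
\]
Both terms on the right are nonpositive, and we integrate in time. The first identity in \eqref{eq:conservation} does not use the divergence constraints, so the argument also applies to $U(t)\psi$.
\end{proof}

\subsection{The field of a moving charge}
Consider a unit charge that rests at the origin for $t\le0$ and moves along $x=ty$ for $t\ge0$, where $|y|<1$. Let $F^y$ be the solution of Maxwell's equations with this source that equals the Coulomb field for $t\le0$. Then
\begin{equation}\label{eq:Fy}
F^y(t)=\nabla\Delta^{-1}\delta_{ty}-\int_0^tU(t-t')\PP(y\,\delta_{t'y})\,dt',\qquad t\ge0.
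\end{equation}
By uniqueness, $F^y$ is the retarded Li\'enard--Wiechert field of this world line. The backward light cone of a point with $|x|<t$ meets the world line at a positive time. Consequently
\begin{equation}\label{eq:LW}
t^2F^y(t,tq)=\mathcal K(q,y)\qquad\text{for }|q|<1.
\end{equation}
Since $|y\times q|=|q\times(q-y)|\le|q||q-y|$, formula \eqref{eq:K} gives
\begin{equation}\label{eq:Kbound}
|\mathcal K(q,y)|\lesssim_\kappa|q-y|^{-2},\qquad|\nabla_q\mathcal K(q,y)|\lesssim_\kappa|q-y|^{-3}\qquad\text{for }|q|\le\kappa,\ |y|<1.
\end{equation}

\section{Proof of Theorem \ref{thm:A}}\label{sec:3}

\subsection{The Lyapunov functional}
For each particle put
\[
\tau=\sqrt{t^2-|X|^2},\qquad\gamma=\frac{v^0}m,\qquad\Gamma=\frac{\gamma\,(t-X\cdot\hat v)}\tau.
\]
The number $\Gamma$ is the Lorentzian product of the future unit vectors $(t,X)/\tau$ and $\gamma(1,\hat v)$. Thus $\Gamma\ge1$. We also have $\dot\tau=\Gamma/\gamma$ and
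\begin{equation}\label{eq:coercive}
|\hat v-q|^2=\frac{2\Gamma\tau}{\gamma t}-\frac1{\gamma^2}-\frac{\tau^2}{t^2}\le\frac{2\tau(\Gamma-1)}{\gamma t}.
\end{equation}
Define
\[
\mathcal L(t)=\int m\tau(\Gamma-1)\,dN+\int_{|x|\le t}(t\en-x\cdot S)\,dx.
\]
Both terms are nonnegative, because $|S|\le\en$.

\begin{proposition}\label{prop:Lyapunov}
For every admissible solution,
\begin{equation}\label{eq:Lyapunov}
\sup_{t\ge t_0}\mathcal L(t)+\int_{t_0}^\infty\!\!\int m\,\frac{\Gamma-1}\gamma\,dN\,dt<\infty.
\end{equation}
\end{proposition}
\begin{proof}
We have $m\tau\Gamma=tv^0-X\cdot v$ and $v^0-\hat v\cdot v=m/\gamma$. Hence
\[
\frac d{dt}\big[m\tau(\Gamma-1)\big]=-m\,\frac{\Gamma-1}\gamma+e\big[t\hat v\cdot E-X\cdot(E+\hat v\times B)\big].
\]
For the field, \eqref{eq:conservation} and $\operatorname{tr}\mathbb T=\en$ give
\begin{equation}\label{eq:dilation}
\partial_t(t\en-x\cdot S)+\Div(tS-\mathbb Tx)=-tj\cdot E+x\cdot(\rho E+j\times B).
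\end{equation}
We integrate the first identity against $N$ and the second over $\{|x|\le t\}$. The terms that couple the particles to the field cancel. On $|x|=t$, the boundary integrand is $t(\en-2\omega\cdot S+\mathbb T\omega\cdot\omega)=t|\alpha|^2$. Therefore
\begin{equation}\label{eq:identity}
\mathcal L'(t)+\int m\,\frac{\Gamma-1}\gamma\,dN=\Phi(t):=t\int_{|x|=t}|\alpha|^2.
\end{equation}

It remains to show that $\Phi$ is integrable. Let $Q=\int\rho\,dx$ and $\widetilde F=F-Qx/(4\pi|x|^3)$, and mark the quantities built from $\widetilde F$ by a tilde. In $\{|x|\ge t\}$ this field solves the vacuum equations, and $\widetilde\alpha=\alpha$. There we also have $\widetilde F(t_0)=\PP F(t_0)+O(|x|^{-3})$, so $\int_{|x|\ge t_0}|x|\,\widetilde\en(t_0)\,dx<\infty$.

For each $u\ge0$, the energy of $\widetilde F$ in $\{|x|\ge t+u\}$ is nonincreasing in $t$. Integration in $u$ gives
\[
\int_{|x|\ge t}(|x|-t)\,\widetilde\en(t)\,dx\lesssim1.
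\]
Now integrate \eqref{eq:dilation} for $\widetilde F$ over $\{|x|\ge t\}$. On a bounded time interval, a cutoff at $|x|\sim R$ produces an error controlled by the energy in $\{|x|\ge R\}$, which vanishes as $R\to\infty$. We obtain
\[
\int_{t_0}^t\Phi\,dt'=\bigg[\int_{|x|\ge t'}(x\cdot\widetilde S-t'\,\widetilde\en)\,dx\bigg]_{t'=t_0}^{t'=t}\le\int_{|x|\ge t}(|x|-t)\,\widetilde\en(t)\,dx+C\lesssim1.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A} (i)]
Estimate \eqref{eq:decay} follows from \eqref{eq:Lyapunov} and \eqref{eq:coercive}, and it contains the bound for $F$ in \eqref{eq:decay2}.

Let $|q|\le\kappa$ and $w=v-V_a(q)$. Then $v_a^0|\hat v_a-q|^2\gtrsim\min\{|w|^2,|w|\}$. Set $\theta(t,x)=\sum_a\int v_a^0|\hat v_a-q|^2f_a\,dv$. Splitting the $v$ integral at $|w|=r$, we get
\[
n\lesssim r^3+\frac{\theta}{\min\{r^2,r\}}.
\]
Taking for $r$ a small multiple of $n^{1/3}$ gives $\min\{n^{5/3},n^{4/3}\}\lesssim\theta$. By \eqref{eq:decay}, $\int\theta\,dx\lesssim1/t$.
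\end{proof}

\begin{remark}
Without \eqref{eq:data}, the energy flux through $|x|=t$ and \eqref{eq:Theta} still give $\int_{t_0}^\infty t^{-1}\Phi\,dt\le2\mathcal E$. Then \eqref{eq:identity} shows that $\mathcal L(t)=o(t)$. So for fields of merely finite energy, the left side of \eqref{eq:decay2} still tends to zero.
\end{remark}

\subsection{Asymptotic velocities}
Define the total dissipation of a particle and the Lorentz factor of $q$ by
\[
\mathcal D=\int_{t_0}^\infty\frac{\Gamma-1}\gamma\,dt,\qquad g(t)=\frac t\tau=\frac1{\sqrt{1-|q|^2}}.
\]
By Proposition \ref{prop:Lyapunov}, $\mathcal D\in L^1(N)$.

\begin{lemma}\label{lem:subluminal}
We have $g^*:=\sup_{t\ge t_0}g(t)\lesssim1+\mathcal D$. In particular, $g^*\in L^1(N)$.
\end{lemma}
\begin{proof}
We use $\tau$ as the parameter along the trajectory, and put $\beta=(1-\Gamma^{-2})^{1/2}$. Since $\beta^2\le2(1-\Gamma^{-1})$ and $d\tau=\Gamma\gamma^{-1}dt$, we have $\int\beta^2d\tau\le2\mathcal D$.

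Write $\gamma(1,\hat v)=\Gamma(t,X)/\tau+\beta\Gamma\nu$, where $\nu$ is a unit spacelike vector orthogonal to $(t,X)$. The time component of $\nu$ is at most $g$ in absolute value. Hence
\[
\Big|\frac{dg}{d\tau}\Big|=\frac{|\gamma-g\Gamma|}{\Gamma\tau}\le\beta\,\frac g\tau.
\]
Since $t-|X|\ge1$, we have $\tau^2\ge t$, that is, $g/\tau\le1$. Using $2\beta\le\frac12+2\beta^2$, we find
\[
\frac d{d\tau}\frac{g^2}\tau\le(2\beta-1)\frac{g^2}{\tau^2}\le-\frac12\,\frac{g^2}{\tau^2}+2\beta^2.
\]
It follows that $\int(g/\tau)^2d\tau\lesssim1+\mathcal D$. By the Cauchy--Schwarz inequality, the total variation of $g$ is $\lesssim1+\mathcal D$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A} (ii)]
By \eqref{eq:coercive} and $\tau\le t$, we have $\int_{t_0}^\infty|\hat v-q|^2dt\le2\mathcal D$. Since $t\dot q=\hat v-q$, the limit $q_\infty$ exists whenever $\mathcal D<\infty$, and
\begin{equation}\label{eq:qrate}
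t\,|q(t)-q_\infty|^2\le\int_t^\infty|\hat v-q|^2dt'.
\end{equation}
The right side is at most $2\mathcal D$, and it tends to zero. Together with \eqref{eq:decay}, this proves \eqref{eq:rate}. Lemma \ref{lem:subluminal} gives $|q_\infty|<1$ and $(1-|q_\infty|^2)^{-1/2}\in L^1(N)$.

Since $\norm{\hat v-q}{L^2(N)}^2$ is integrable in time, there are times $T_k\to\infty$ at which it is $o(1/T_k)$. Almost every particle keeps $q$ in a compact subset of $B_1$, and $V$ is Lipschitz near such a set. Thus
\begin{equation}\label{eq:goodtimes}
T_k^{-1/2}\,p(T_k)\to0\quad\text{in measure}.
\end{equation}

Fix $y\in B_1$ and $\varepsilon>0$. By \eqref{eq:qrate} and \eqref{eq:goodtimes}, the particles with $q_\infty=y$ satisfy $|q(T_k)-y|\le\varepsilon T_k^{-1/2}$ and $|p(T_k)|\le\varepsilon T_k^{1/2}$, apart from a set whose measure tends to zero. Lemma \ref{lem:Liouville} then gives $\mu(\{y\})\lesssim\varepsilon^6$. Hence $\mu$ has no atoms.
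\end{proof}

\subsection{The limit of the rescaled field}
We will need a rate of convergence in Section \ref{sec:4}.

\begin{proposition}\label{prop:field}
For $\psi\in C_c^\infty(B_\kappa)$,
\[
\Big|\int\big(G(t,q)-F_\infty(q)\big)\psi(q)\,dq\Big|\lesssim_\kappa t^{-1/2}\int\jap\xi|\widehat\psi(\xi)|\,d\xi.
\]
\end{proposition}
\begin{proof}
By \eqref{eq:Maxwell}, $F(t)=U(t-t_0)\PP F(t_0)+F^{\rm ret}(t)$, where
\[
F^{\rm ret}(t)=\nabla\Delta^{-1}\rho(t)-\int_{t_0}^tU(t-t')\PP j(t')\,dt'.
\]
By \eqref{eq:Huygens}, the free part contributes $O(t^{-1/2})$ to $G$ in $L^2(B_\kappa)$. This is acceptable, since $\norm\psi{L^2}\lesssim\norm{\widehat\psi}{L^1}$.

Let $F^*=\int eF^{q_\infty}dN$, and let $\rho^*$, $j^*$ be its sources. By \eqref{eq:LW}, $t^2F^*(t,tq)=F_\infty(q)$ in $B_1$. By \eqref{eq:rate},
\begin{align*}
|\widehat\rho-\widehat{\rho^*}|(t,\xi)&\lesssim|\xi|\int|X-tq_\infty|\,dN\lesssim|\xi|t^{1/2},\\
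|\widehat j-\widehat{j^*}|(t,\xi)&\lesssim\int\big(|\hat v-q_\infty|+|\xi||X-tq_\infty|\big)dN\lesssim t^{-1/2}+|\xi|t^{1/2}.
\end{align*}
Comparing $F^{\rm ret}$ with \eqref{eq:Fy}, where the interval $[0,t_0]$ contributes $O(1)$, we get
\[
|\widehat{F^{\rm ret}}-\widehat{F^*}|(t,\xi)\lesssim t^{1/2}+|\xi|t^{3/2}.
\]
So the Fourier transform of $q\mapsto t^2(F^{\rm ret}-F^*)(t,tq)$ is $O(t^{-1/2}\jap\xi)$. Parseval's identity finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A} (iii)]
By \eqref{eq:decay2}, $G(t)$ is bounded in $L^2(B_\kappa)$, so Proposition \ref{prop:field} gives the weak convergence. Passing to the limit in Gauss's law yields $\Div E_\infty=\sum_ae_a\mu_a$ in $B_1$. If this measure is nonzero, then $F_\infty\neq0$ in some $B_\kappa$. The lower bound follows from the weak lower semicontinuity of the norm.
\end{proof}

\subsection{The radiation field}
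\begin{proof}[Proof of Theorem \ref{thm:A} (iv)]
Fix $R\ge1$. Take $\chi$ as in Lemma \ref{lem:flux}, equal to $1$ on $(-\infty,R]$ and to $0$ on $[2R,\infty)$, and evaluate it at $t-|x|$. By \eqref{eq:decay},
\begin{equation}\label{eq:inner}
\norm{(1-\chi)F(t)}{L^2}\le CR^{-1/2},
\end{equation}
with $C$ independent of $R$ and $t$. For $t\ge4R+4$, equation \eqref{eq:Maxwell} gives
\[
(\partial_t+i\curl)(\chi F)=\chi'\Theta F-\chi j.
\]
Let $\psi\in H^2$ and $\phi(t)=U(t)\psi$. For $T'>T\ge\max\{t_0,4R+4\}$,
\begin{equation}\label{eq:pairing}
\Big[\big\langle U(-t)\chi F,\psi\big\rangle\Big]_T^{T'}=\int_T^{T'}\langle\chi'\Theta F,\phi\rangle\,dt-\int e\int_T^{T'}\chi\,\hat v\cdot\overline{\phi(t,X)}\,dt\,dN.
\end{equation}
We apply the Cauchy--Schwarz inequality for the nonnegative form $\Theta$, and then Lemma \ref{lem:flux}. This bounds the first term by $o(1)\norm\psi{L^2}$ as $T\to\infty$, uniformly in $T'$.

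In the second term, only times with $t-|X|\le2R$ contribute. At such times $g^2\ge t/(4R)$. So for each particle they form an interval $J\subset[T,4R(g^*)^2]$. Write
\[
|\hat v\cdot\overline\phi|\le|\omega\cdot\phi|+|\hat v-\omega||\phi|.
\]
Since $|\hat v-\omega|^2\le2\frac d{dt}(t-|X|)$, we have $\int_J|\hat v-\omega|^2dt\le4R$. Also $\norm\phi{L^\infty}\lesssim\norm\psi{H^2}$. For $t\in J$, the ball $B(X,1)$ lies in $\{0\le t-|x|\le2R+1\}$. Sobolev's inequality on this ball gives
\[
|\omega\cdot\phi|(t,X)\lesssim\sum_{|\beta|\le2}\norm{\omega\cdot\partial^\beta\phi(t)}{L^2(0\le t-|x|\le2R+1)}+t^{-1}\norm\psi{H^2}.
\]
By \eqref{eq:Theta} and Lemma \ref{lem:flux}, used with a cutoff that is strictly decreasing on $[0,2R+1]$, the right side has $L^2_t$ norm $\lesssim_R\norm\psi{H^2}$. Since $|J|^{1/2}\lesssim_Rg^*$, the second term in \eqref{eq:pairing} is at most
\[
C_R\norm\psi{H^2}\int_{\{4R(g^*)^2\ge T\}}g^*\,dN.
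\]
This tends to zero as $T\to\infty$, by Lemma \ref{lem:subluminal}.

Thus $U(-t)\chi F$ converges in $H^{-2}$. Since $R$ is arbitrary in \eqref{eq:inner}, $U(-t)F$ also converges in $H^{-2}$. It is bounded in $L^2$, so the limit $F_+$ is in $L^2$, and the convergence holds in every $H^{-s}$ with $s>0$. Moreover $\Div U(-t)F=\rho(t)$ tends to zero in $L^1_{\rm loc}$ by \eqref{eq:decay2}, so $\Div F_+=0$.

If the momenta stay bounded, then $\chi j=0$ for large $t$. The second term in \eqref{eq:pairing} then vanishes, and the same argument gives convergence in $L^2$.
\end{proof}

\section{Proof of Theorem \ref{thm:B}}\label{sec:4}

Fix an integer $K\ge2$, and put $\kappa=1-1/K$ and $\kappa'=1-1/(2K)$. Let $\Omega_K$ be the set of particles such that
\begin{equation}\label{eq:OmegaK}
\begin{gathered}
|q(t)|\le\kappa\ \text{ for all }t\ge t_0,\qquad|q(t)-q_\infty|\le t^{-1/2}\ \text{ for all }t\ge\max\{K,t_0\},\\
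\mu(B(q_\infty,r))\le Kr^3\ \text{ for all }r>0.
\end{gathered}
\end{equation}
By Lemma \ref{lem:subluminal} and \eqref{eq:qrate}, the sets $\Omega_K$ exhaust the particles with regular $q_\infty$, up to a null set. Constants in this section may depend on $K$, and $t$ is large in terms of $K$. On $\Omega_K$ we define
\[
L=e\Lambda_{q_\infty}F_\infty(q_\infty).
\]
By \eqref{eq:Kbound} and \eqref{eq:OmegaK}, $|F_\infty(q_\infty)|+|L|\lesssim1$. By \eqref{eq:Z}, $Z_a(q_\infty)=DV(q_\infty)^{-1}L$.

We split the field at the length
\[
\ell=th,\qquad h=t^{-1/10}.
\]
Choose a real $\eta\in C_c^\infty(B_1)$ with $\int\eta=1$ whose moments of orders $1,\dots,19$ vanish. Set $\eta_r=r^{-3}\eta(\cdot/r)$. Subsection \ref{sub:low} treats $\eta_\ell*F$, and Subsection \ref{sub:high} treats the remainder.

\subsection{Low frequencies}\label{sub:low}

\begin{lemma}\label{lem:low}
We have
\begin{equation}\label{eq:L1}
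\norm{F_\infty-\eta_h*F_\infty}{L^1(B_{\kappa+h})}\lesssim h\log t.
\end{equation}
For a particle in $\Omega_K$ and $|q'-q_\infty|\le h$,
\begin{equation}\label{eq:low}
|\eta_h*F_\infty(q')-F_\infty(q_\infty)|+|\eta_h*G(t,q')-F_\infty(q_\infty)|\lesssim h\log t.
\end{equation}
\end{lemma}
\begin{proof}
For $|q|\le\kappa+h$ and $|q'-q|\le h$, the bounds \eqref{eq:Kbound} give
\[
\big|(\eta_h*\mathcal K(\cdot,y))(q')-\mathcal K(q,y)\big|\lesssim\min\{|q-y|^{-2},\,h|q-y|^{-3}\}.
\]
Indeed, the first bound is immediate when $|q-y|\le4h$, and otherwise the second follows from the mean value theorem.

Taking $q'=q$ and integrating in $q$ proves \eqref{eq:L1}. Taking $q=q_\infty$ and integrating against $d\mu(y)$ over dyadic shells, with \eqref{eq:OmegaK}, bounds the first term in \eqref{eq:low}. Finally, Proposition \ref{prop:field} with $\psi=\eta_h(q'-\cdot)$ gives
\[
|\eta_h*(G-F_\infty)(q')|\lesssim t^{-1/2}h^{-4}=h.\qedhere
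\]
\end{proof}

\subsection{High frequencies and the change of variables}\label{sub:high}
For a constant vector $y$ with $|y|\le\kappa$, equation \eqref{eq:Maxwell} reads
\[
(\partial_t+y\cdot\nabla)F+j=(y\cdot\nabla-i\curl)F.
\]
The operator on the right commutes with $\PP$, and on $\xi^\perp$ its symbol has the eigenvalues $i(y\cdot\xi\pm|\xi|)$. These do not vanish for $\xi\neq0$, because $|y|<1$. So the multiplier
\[
R_y=(y\cdot\nabla-i\curl)^{-1}\PP
\]
is homogeneous of degree $-1$, and its symbol is smooth in $y$ and in $\xi\ne0$. Its kernel is smooth away from the origin and homogeneous of degree $-2$.

Let $H=1-\eta_\ell*$ and $W(t,x,y)=(HR_yF(t))(x)$. Decomposing $F=(1-\PP)F+\PP F$, we obtain
\begin{equation}\label{eq:split}
HF=H\nabla\Delta^{-1}\rho+HR_yj+(\partial_t+y\cdot\nabla_x)W-(\partial_tH)R_yF.
\end{equation}
Put $k_r(x)=|x|^{-2}\jap{x/r}^{-20}$. By Taylor's formula and the moment conditions on $\eta$, the kernels of
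\[
H\nabla\Delta^{-1},\qquad H\partial_y^\beta R_y\ \ (|\beta|\le2),\qquad t(\partial_tH)R_y
\]
are $O(k_\ell)$, and their gradients are $O(|x|^{-1}k_\ell)$. The function $W$ is $C^1$. To see this, split the kernel into a compactly supported part, which acts on $F\in C^1$, and a smooth tail, which acts on $F\in C_tL^2\cap C^1_tH^{-1}$.

For $|q|\le\kappa$ we define the corrected momentum
\begin{equation}\label{eq:P}
P=p-eA(t,q),\qquad A(t,q)=t\,\Lambda_qW(t,tq,q).
\end{equation}
Since $A$ depends only on $(t,q)$, Lemma \ref{lem:Liouville} applies to sets on which $|P|\le\Pi$. The errors will be measured by
\begin{gather*}
\mathcal C(t,q)=\int k_h(q-q')\,t^3n(t,tq')\,dq',\qquad\mathcal W(t,q)=\big(k_h*|G(t)|\big)(q),\\
\mathcal V(t,q)=|G(t,q)|+t^2\sup_{|y|\le\kappa}|\nabla_xW(t,tq,y)|.
\end{gather*}

\begin{lemma}\label{lem:high}
We have $|A|\lesssim\mathcal W$ on $B_\kappa$, and
\begin{equation}\label{eq:WV}
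\norm{\mathcal W(t)}{L^3(B_\kappa)}\lesssim h^{1/2},\qquad\norm{\mathcal V(t)}{L^2(B_\kappa)}\lesssim1.
\end{equation}
Along every particle in $\Omega_K$,
\begin{equation}\label{eq:Pdot}
|t\dot P-L|\lesssim h^{1/2}+\mathcal C+\mathcal W+\frac{|p|\mathcal V+|p|^2}t.
\end{equation}
\end{lemma}
\begin{proof}
After rescaling, the kernel bounds give, at $x=tq$,
\begin{equation}\label{eq:kernelbounds}
\begin{gathered}
t|W|+t|\nabla_yW|+t^2|(\partial_tH)R_yF|\lesssim\mathcal W,\\
t^2|H\nabla\Delta^{-1}\rho|+t^2|HR_yj|\lesssim\mathcal C.
\end{gathered}
\end{equation}
In particular $|A|\lesssim\mathcal W$.

By \eqref{eq:decay2} and conservation of energy, $\norm G{L^2(B_{\kappa'})}\lesssim1$ and $\norm G{L^2(\R^3)}\lesssim t^{1/2}$. So the part of $G$ outside $B_{\kappa'}$ contributes $O(h^{20}t^{1/2})=O(t^{-3/2})$ to $\mathcal W$ and $\mathcal V$ on $B_\kappa$. For the part inside $B_{\kappa'}$, the bound on $\mathcal W$ follows from Young's inequality and $\norm{k_h}{L^{6/5}}\lesssim h^{1/2}$. The bound on $\mathcal V$ follows from the embedding $H^2_y(B_\kappa)\subset L^\infty_y$ and Plancherel's theorem, since the symbols of $\nabla H\partial_y^\beta R_y$ are uniformly bounded. This proves \eqref{eq:WV}.

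Along a particle, $A=t\Lambda_qW(t,X,q)$, with $\dot X=q+(\hat v-q)$ and $t\dot q=\hat v-q$. By the chain rule and \eqref{eq:kernelbounds},
\[
t\frac{dA}{dt}=t^2\Lambda_q\big[(\partial_t+y\cdot\nabla_x)W\big]_{y=q}+O\big(\mathcal W+|\hat v-q|\mathcal V\big).
\]
Inserting \eqref{eq:split}, we get
\[
t\frac{dA}{dt}=\Lambda_q(G-\eta_h*G)+O\big(\mathcal C+\mathcal W+|\hat v-q|\mathcal V\big).
\]
We multiply this by $e$ and subtract it from \eqref{eq:pdot}. Since $|\Lambda_{\hat v}G-\Lambda_qG|\le|\hat v-q|\mathcal V$ and $|\hat v-q|\lesssim|p|/t$, the result is
\[
t\dot P=e\Lambda_q(\eta_h*G)+O\Big(\mathcal C+\mathcal W+\frac{|p|\mathcal V+|p|^2}t\Big).
\]
By \eqref{eq:low} and \eqref{eq:OmegaK}, the first term equals $L+O(h\log t)$.
\end{proof}

The next estimate is the core of the proof. It uses only the total mass of the particles that generate $\mathcal C$, so the particles outside $\Omega_K$ may behave arbitrarily.

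\begin{proposition}\label{prop:average}
Let $1\le\Pi\le t^{1/2}$, and let $\Sigma\subset\Omega_K$ be a set on which $|P(t)|\le\Pi$. Then, at time $t$,
\begin{equation}\label{eq:average}
\int_\Sigma\Big(|t\dot P-L|+|A|+\frac{|p|^2}t\Big)dN\lesssim t^{-1/20}\Pi+t^{-1/2}\Pi^2.
\end{equation}
\end{proposition}
\begin{proof}
Let $\varrho=\varrho_\Sigma$ be as in Lemma \ref{lem:Liouville}. On $\Sigma$ we have $|p|\lesssim\Pi+\mathcal W$. All norms below are taken over $B_\kappa$. H\"older's inequality and \eqref{eq:WV} give
\begin{align*}
\int_\Sigma\mathcal W\,dN&\le\norm{\mathcal W}{L^3}\norm\varrho{L^{3/2}}\lesssim t^{-1/20}\Pi,\\
\int_\Sigma|p|\mathcal V\,dN&\lesssim\norm{\mathcal V}{L^2}\big(\Pi\norm\varrho{L^2}+\norm{\mathcal W}{L^3}\norm\varrho{L^6}\big)\lesssim\Pi^{5/2},\\
\int_\Sigma|p|^2dN&\lesssim\Pi^2+\norm{\mathcal W}{L^3}^2\norm\varrho{L^3}\lesssim\Pi^2.
\end{align*}
These terms are acceptable, since $t^{-1}\Pi^{5/2}\le t^{-1/2}\Pi^2$.

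It remains to estimate $\mathcal C$. If two particles of $\Sigma$ have $q(t)$ in the same ball of radius $r$, then their asymptotic velocities differ by at most $2(r+t^{-1/2})$. Thus \eqref{eq:OmegaK} and Lemma \ref{lem:Liouville} give, for every $q'$,
\[
\int_{B(q',r)}\varrho\,dq\lesssim\min\{\Pi^3r^3,\,(r+t^{-1/2})^3\}.
\]
Summing over dyadic $r$, we obtain
\[
\int k_h(q-q')\varrho(q)\,dq\lesssim\sum_{r\le t^{-1/2}}\frac{\min\{\Pi^3r^3,t^{-3/2}\}}{r^2}+\sum_{r>t^{-1/2}}r\jap{r/h}^{-20}\lesssim t^{-1/2}\Pi^2+h.
\]
The measure $t^3n(t,tq')\,dq'$ has total mass $N(\Omega)$. By Fubini's theorem, $\int_\Sigma\mathcal C\,dN\lesssim t^{-1/2}\Pi^2+h$. Now \eqref{eq:average} follows from \eqref{eq:Pdot}.
\end{proof}

\subsection{The stopping time argument}

\begin{proposition}\label{prop:bootstrap}
For every $\delta>0$ there are $\Omega'\subset\Omega_K$ and $T,C'>0$ such that $N(\Omega_K\setminus\Omega')<\delta$ and
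\begin{equation}\label{eq:final}
\int_{\Omega'}\Big(|t\dot P-L|+|A|+\frac{|p|^2}t\Big)dN\le C't^{-1/40}\qquad\text{for }t\ge T.
\end{equation}
\end{proposition}
\begin{proof}
Let $T_k$ be the times in \eqref{eq:goodtimes}. Apply Lemma \ref{lem:Liouville} to the subset of $\Omega_K$ where $|p(T_k)|\le T_k^{1/2}$. By \eqref{eq:WV}, the integral of $|A|$ over this subset at time $T_k$ is $\lesssim T_k^{1/2-1/20}$. Hence
\begin{equation}\label{eq:start}
T_k^{-1/2}P(T_k)\to0\quad\text{in measure on }\Omega_K.
\end{equation}

Let $0<\varepsilon<1$, let $T=T_k$ with $\varepsilon T^{1/2}\ge1$, and put
\[
\Pi(t)=\varepsilon T^{1/2}(t/T)^{1/40}.
\]
Then $1\le\Pi(t)\le t^{1/2}$ for $t\ge T$. Define
\[
\Sigma_t=\big\{\text{particles in }\Omega_K:\ |P(T)|\le\tfrac12\Pi(T)\text{ and }|P|<\Pi\text{ on }[T,t]\big\},
\qquad\Omega'=\bigcap_{t\ge T}\Sigma_t.
\]
A particle in $\Sigma_T\setminus\Omega'$ has a first time $t_*$ with $|P(t_*)|=\Pi(t_*)$. Since $\Pi$ is increasing, it satisfies $\int_T^{t_*}|\dot P|\,\Pi^{-1}dt\ge\frac12$. Therefore, by Proposition \ref{prop:average} and $|L|\lesssim1$,
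\begin{align*}
N(\Sigma_T\setminus\Omega')&\le2\int_T^\infty\frac1{\Pi(t)}\int_{\Sigma_t}|\dot P|\,dN\,dt\\
&\lesssim\int_T^\infty\Big(\frac1\Pi+t^{-1/20}+t^{-1/2}\Pi\Big)\frac{dt}t\lesssim\frac1{\varepsilon T^{1/2}}+T^{-1/20}+\varepsilon.
\end{align*}
The constants do not depend on $\varepsilon$ or $T$. We first choose $\varepsilon$ small and then $k$ large. In view of \eqref{eq:start}, this gives $N(\Omega_K\setminus\Omega')<\delta$. Finally, \eqref{eq:final} is Proposition \ref{prop:average} with $\Sigma=\Omega'$ and $\Pi=\Pi(t)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Since $K$ and $\delta$ are arbitrary, it suffices to study the regular particles on the sets $\Omega'$.

(i) By \eqref{eq:final} and Fubini's theorem, almost every particle in $\Omega'$ satisfies
\begin{equation}\label{eq:ae}
\int_T^\infty t^{1/50}\Big(|t\dot P-L|+|A|+\frac{|p|^2}t\Big)\frac{dt}t<\infty.
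\end{equation}
Hence $P(t)=L\log t+P_\infty+O(t^{-1/50})$ for some vector $P_\infty$. Let $M=DV(q_\infty)^{-1}$, and recall that $|q-q_\infty|\le t^{-1/2}$. Then \eqref{eq:qdot} becomes
\begin{equation}\label{eq:qdot2}
t^2\dot q=M(L\log t+P_\infty)+O\Big(t^{-1/50}+|A|+\frac{|p|^2}t\Big).
\end{equation}
We divide by $t^2$ and integrate from $t$ to $\infty$, using \eqref{eq:ae} for the error terms. This gives
\[
tq_\infty-X(t)=ML\log t+M(L+P_\infty)+O(t^{-1/50}).
\]
Since $ML=Z_a(q_\infty)$, this is \eqref{eq:traj} with $x_\infty=-M(L+P_\infty)$.

(ii) Denote the left side of \eqref{eq:modscat} by $\tilde f_a(t)$. It is bounded by $\norm{f_a(t_0)}{L^\infty}$. It is also the density of the distribution of $(Y(t),v(t))$ over the species $a$, where
\[
Y=X-t\hat v+Z_a(\hat v)\log t.
\]
Since $t\hat v-X=t^2\dot q$, formulas \eqref{eq:qdot2} and \eqref{eq:final} show that
\begin{equation}\label{eq:Y}
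Y-\big(Z_a(\hat v)-Z_a(q_\infty)\big)\log t\to-MP_\infty\quad\text{in measure on }\Omega'.
\end{equation}

We claim that $(Z_a(\hat v)-Z_a(q_\infty))\log t\to0$ in measure on $\Omega'$. Let $\Omega'_t$ be the subset of $\Omega'$ where $|X-t\hat v|\le\log^2t$. By \eqref{eq:qdot2} and \eqref{eq:final}, $N(\Omega'\setminus\Omega'_t)\to0$. On $\Omega'_t$ we have $|\hat v-q_\infty|\le h$. Since the $f_a$ are bounded, the distribution of $\hat v(t)$ over $\Omega'_t$ has density $\lesssim\log^6t$. Lemma \ref{lem:low} now gives
\[
\int_{\Omega'_t}|F_\infty(\hat v)-F_\infty(q_\infty)|\,dN\lesssim\log^6t\,\norm{F_\infty-\eta_h*F_\infty}{L^1(B_{\kappa+h})}+h\log t\lesssim h\log^7t.
\]
The coefficients in \eqref{eq:Z} are smooth in $B_1$, so the claim follows.

By \eqref{eq:Y} and \eqref{eq:rate}, $(Y,v)\to(-MP_\infty,V(q_\infty))$ in measure on the set of regular particles. Their contribution to $\tilde f_a(t)$ therefore converges against bounded continuous functions. The limit is a measure with a bounded density $f_{a,\infty}$, and under it $\hat v_a$ has the distribution $\mu_a^{\rm ac}$.

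The contribution of the other particles is also bounded in $L^\infty$, and its distribution of $\hat v_a$ converges to the singular measure $\mu_a-\mu_a^{\rm ac}$. Any weak-$*$ limit point is thus a nonnegative function whose distribution of $\hat v_a$ is absolutely continuous and is dominated by a singular measure. Such a function vanishes. This proves \eqref{eq:modscat}. If $\mu_a=\mu_a^{\rm ac}$, then $\tilde f_a(t)$ is uniformly bounded and tight as $t\to\infty$, so the convergence is weak in $L^1$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{A01} S. Alinhac, \emph{The null condition for quasilinear wave equations in two space dimensions I}, Invent. Math. \textbf{145} (2001), 597--618.

\bibitem{B25} L. Bigorgne, \emph{Global existence and modified scattering for the solutions to the Vlasov--Maxwell system with a small distribution function}, Anal. PDE \textbf{18} (2025), 629--714.

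\bibitem{Br26} E. Breton, \emph{Modified scattering for small data solutions to the Vlasov--Maxwell system: a short proof}, Asymptot. Anal. \textbf{148} (2026), 707--725.

\bibitem{DL89} R. J. DiPerna and P.-L. Lions, \emph{Global weak solutions of Vlasov--Maxwell systems}, Comm. Pure Appl. Math. \textbf{42} (1989), 729--757.

\bibitem{FOPW23} P. Flynn, Z. Ouyang, B. Pausader and K. Widmayer, \emph{Scattering map for the Vlasov--Poisson system}, Peking Math. J. \textbf{6} (2023), 365--392.

\bibitem{GSc88} R. Glassey and J. Schaeffer, \emph{Global existence for the relativistic Vlasov--Maxwell system with nearly neutral initial data}, Comm. Math. Phys. \textbf{119} (1988), 353--384.

\bibitem{GS84} R. Glassey and W. Strauss, \emph{Remarks on collisionless plasmas}, Contemp. Math. \textbf{28} (1984), 269--279.

\bibitem{GS86} R. Glassey and W. Strauss, \emph{Singularity formation in a collisionless plasma could occur only at high velocities}, Arch. Rational Mech. Anal. \textbf{92} (1986), 59--90.

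\bibitem{GS87} R. Glassey and W. Strauss, \emph{Absence of shocks in an initially dilute collisionless plasma}, Comm. Math. Phys. \textbf{113} (1987), 191--208.

\bibitem{H90} E. Horst, \emph{Symmetric plasmas and their decay}, Comm. Math. Phys. \textbf{126} (1990), 613--633.

\bibitem{HK24} W. Huang and H. Kwon, \emph{Scattering of the Vlasov--Riesz system in the three dimensions}, arXiv preprint, July 2024.

\bibitem{IR96} R. Illner and G. Rein, \emph{Time decay of the solutions of the Vlasov--Poisson system in the plasma physical case}, Math. Methods Appl. Sci. \textbf{19} (1996), 1409--1413.

\bibitem{IPWW22} A. Ionescu, B. Pausader, X. Wang and K. Widmayer, \emph{On the asymptotic behavior of solutions to the Vlasov--Poisson system}, Int. Math. Res. Not. (2022), 8865--8889.

\bibitem{K66} T. Kato, \emph{Wave operators and similarity for some non-selfadjoint operators}, Math. Ann. \textbf{162} (1966), 258--279.

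\bibitem{MPB} G. Mattingly, S. Pankavich and J. Ben-Artzi, \emph{Sharp time decay and scattering of small data solutions to the relativistic Vlasov--Maxwell system}, arXiv:2609.29013.

\bibitem{OAI} OpenAI, \emph{Global classical solutions of the three-dimensional relativistic Vlasov--Maxwell system}, preprint, September 2026, \url{github.com/openai/math}.

\bibitem{PB} S. Pankavich and J. Ben-Artzi, \emph{Modified scattering of solutions to the relativistic Vlasov--Maxwell system inside the light cone}, arXiv preprint, 2023.

\bibitem{P96} B. Perthame, \emph{Time decay, propagation of low moments and dispersive effects for kinetic equations}, Comm. Partial Differential Equations \textbf{21} (1996), 659--686.

\bibitem{R90} G. Rein, \emph{Generic global solutions of the relativistic Vlasov--Maxwell system of plasma physics}, Comm. Math. Phys. \textbf{135} (1990), 41--78.

\end{thebibliography}

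\end{document}
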